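\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title{No Cantor set is generically universal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A pattern is universal in a collection of sets if each of these sets contains an affine copy of it. Erd\H{o}s conjectured that only finite patterns are universal in the sets of positive measure. We show that for every Cantor set in $\R^d$ there is a dense $G_\delta$ set of full measure containing no affine copy of it. This proves a conjecture of Gallagher, Lai and Weber. We also prove the conjecture of Erd\H{o}s for all uncountable sets, and for all sets whose closure has infinite Cantor--Bendixson rank. Both results extend to copies by $C^1$ maps whose derivative has a prescribed modulus of continuity. In that form they are sharp: some Cantor set has a $C^1$ copy in every set of positive measure, and sets of arbitrarily large finite rank can have $C^\infty$ copies in all such sets. Finally, we show that Svetic's question on arbitrary uncountable sets is independent of ZFC.
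\end{abstract}

\maketitle

\section{Introduction}

Which patterns must appear in every large set? When ``large'' means positive Lebesgue measure, Steinhaus \cite{Steinhaus} showed that all finite patterns do. When it means full measure, all countable patterns do. This paper concerns patterns beyond these two classes. We first fix the terminology, writing $m$ for Lebesgue measure.

\begin{definition}
Let $A\subset\R^d$.
\begin{enumerate}
\item An {\bf affine copy} of $A$ is a set $t+T(A)$, with $t\in\R^d$ and $T$ an invertible linear map.
\item A subset of $\R^d$ is {\bf generic} if it is a dense $G_\delta$ set whose complement is null.
\item $A$ is {\bf measure universal}, {\bf full measure universal} or {\bf generically universal} if an affine copy of $A$ lies in every measurable set of positive measure, every set of full measure, or every generic set, respectively.
\item $A$ is a {\bf Cantor set} if it is non-empty, compact, perfect and totally disconnected.
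\end{enumerate}
\end{definition}

Each property in (3) implies the next, so generic non-universality is the strongest negative conclusion of the three.

\medskip

{\bf Conjecture (Erd\H{o}s):} Every measure universal subset of $\R$ is finite.

\medskip

Surveys of this problem are given in \cite{Svetic,JLM}. Falconer \cite{Falconer} and Eigen \cite{Eigen} proved the conjecture for sequences $a_n\downarrow0$ with $a_{n+1}/a_n\to1$. Bourgain \cite{Bourgain} proved it for sums of three infinite sets, and Kolountzakis \cite{Kolo} obtained a probabilistic criterion and an almost everywhere version. Geometric sequences were settled recently by OpenAI \cite{OpenAI}; see \cite{IY} for an exposition and \cite{JX} for sequences whose adjacent ratios are bounded below. Nonlinear copies are studied in \cite{FLX,BY}.

The conjecture has remained open even for Cantor sets. Talagrand \cite{Talagrand} and Erd\H{o}s, Kunen and Mauldin \cite{EKM} constructed a null set meeting all \emph{translates} of a given Cantor set in $\R$. Gallagher, Lai and Weber \cite{GLW} proved that Cantor sets of positive Newhouse thickness, and projectively thick Cantor sets in $\R^d$, are not generically universal. They conjectured the same for all Cantor sets in $\R^d$. Kolountzakis \cite{Kolo2} then treated certain thin symmetric Cantor sets. Shmerkin and Yavicoli \cite{SY} proved the conjecture of \cite{GLW} for sets whose logarithmic Hausdorff dimension exceeds $1$ or whose logarithmic packing dimension exceeds $2$. Iosevich, Kulkarni, Mora Cu\'ellar, Rojas Aravena and Yavicoli \cite{IKMRY} showed that supports of Rajchman measures are not measure universal. For an arbitrary Cantor set, null sets meeting \emph{almost every} copy were constructed in \cite{SY}, and by Maxmud and Suomala \cite{MS} using percolation on trees.

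\subsection{Main Results.}
We remove all size and structure assumptions on the Cantor set. Our method allows nonlinear copies, in the following sense. A {\bf modulus} is a non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ with $\omega(r)\to0$ as $r\to0$.

\begin{definition}
Fix a modulus $\omega$. For a bounded set $A\subset\R^d$ and an integer $L\ge1$, let $\F_L(A)$ consist of the maps $f=(f_1,\dots,f_k)$, with $k\geq 1$ arbitrary, which are $C^1$ on the open $1/L$-neighborhood of $A$, satisfy there
$$
|f_i|\le L,\qquad |\nabla f_i|\le L,\qquad |\nabla f_i(x)-\nabla f_i(y)|\le L\,\omega(|x-y|),
$$
and satisfy $\max_i|f_i(a)-f_i(b)|\ge|a-b|/L$ for all $a,b\in A$. We call $f(A)\subset\R^k$ an {\bf $\omega$-copy} of $A$ if $f\in\F_L(A)$ for some $L$.
\end{definition}

Note that $\F_L(A)\subset\F_{L'}(A')$ when $L\le L'$ and $A'\subset A$. Affine copies are $\omega$-copies for every $\omega$. The single modulus $\omega(r)=1/\log(2+1/r)$ covers all $C^{1,\alpha}$ diffeomorphisms, for all $\alpha>0$. Here is our main theorem.

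\begin{theorem}\label{thm_Cantor}
Let $K\subset\R^d$ be a Cantor set and $\omega$ a modulus. There is a generic set $G\subset\R$ such that none of the products $G^k$ contains an $\omega$-copy of $K$. In particular, the generic set $G^d$ contains no affine copy of $K$, so no Cantor set is generically universal.
\end{theorem}

When $d=1$, the null set $M=\R\setminus G$ satisfies $K+\lambda M=\R$ for all $\lambda\ne0$. This answers a question of Jung and Lai \cite{JL}, stated as a conjecture in \cite{JLM}. Degenerate maps can be included as well.

\begin{corollary}\label{cor_degenerate}
\begin{enumerate}
\item For every compact $K\subset\R^d$ there is a generic $G\subset\R$ containing no uncountable set of the form $g(K)$, with $g:\R^d\to\R$ affine.
\item For every Cantor set $K\subset\R$ there is a generic $G\subset\R$ containing no set $f(K)$, with $f$ non-constant and real analytic on an open interval containing $K$.
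\end{enumerate}
\end{corollary}

For measure non-universality much less than a Cantor set is needed.

\begin{definition}
A {\bf $0$-cluster} is a one-point set. An {\bf $(n+1)$-cluster} is a union of two $n$-clusters $P_0,P_1$ with $\dist(P_0,P_1)>2\max(\diam P_0,\diam P_1)$. A set is {\bf branching} if it contains an $n$-cluster for every $n$.
\end{definition}

Let $A^{(0)}=\overline A$, and let $A^{(n+1)}$ be the set of limit points of $A^{(n)}$. If all $A^{(n)}$ are non-empty, then $A$ is branching (Lemma \ref{lem_rank}).

\begin{theorem}\label{thm_branching}
Let $A\subset\R^d$ be bounded and branching, let $\omega$ be a modulus and let $\eps>0$. There is an open set $U\subset\R$ with $m(U)<\eps$ such that none of the products $(\R\setminus U)^k$ contains an $\omega$-copy of $A$. Consequently, every measure universal set $A$ satisfies $A^{(n)}=\emptyset$ for some finite $n$. In particular, no uncountable set is measure universal.
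\end{theorem}

In the statements about $\omega$-copies, the modulus cannot be dropped, and infinite Cantor--Bendixson rank cannot be replaced by any finite rank.

\begin{theorem}\label{thm_sharp}
\begin{enumerate}
\item For every $n\ge1$ there is a compact $A\subset\R$ with $A^{(n)}\ne\emptyset$ such that every set of positive measure contains $f(A)$ for some $C^\infty$ diffeomorphism $f$ of $\R$.
\item There is a Cantor set $A\subset\R$ such that every set of positive measure contains $f(A)$ for some bi-Lipschitz $C^1$ diffeomorphism $f$ of $\R$.
\end{enumerate}
\end{theorem}

Feng, Lai and Xiong \cite{FLX} proved that lacunary sequences, and a set with infinitely many limit points, have bi-Lipschitz copies in all sets of positive measure. They asked whether a Cantor set can have this property. Part (2) shows that it can.

Finally, Svetic \cite{Svetic} asked whether the following statement is true.
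\begin{itemize}
\item[(S)] For each uncountable $X\subset\R$, some subset of $[0,1]$ of measure $1$ contains no affine copy of $X$.
\end{itemize}
Uncountable analytic sets contain Cantor sets \cite{Kechris}, so Theorem \ref{thm_Cantor} proves (S) for all analytic $X$. For arbitrary $X$ the answer depends on set theory.

\begin{theorem}\label{thm_Svetic}
Statement {\rm (S)} holds after adding $\aleph_2$ Cohen reals, and it fails under Martin's axiom with $2^{\aleph_0}>\aleph_1$. Hence it is independent of ZFC, provided ZFC is consistent.
\end{theorem}

\subsection{Some discussion and open problems.}
The table records the resulting picture for affine copies of subsets of $\R$.

\medskip
\begin{center}\small
\begin{tabular}{|c|c|c|}
\hline
 & Measure universal & Full measure universal\\ \hline
Finite sets & Yes & Yes\\ \hline
Infinite, not branching & Open in general & Yes\\ \hline
Countable and branching & No (Theorem \ref{thm_branching}) & Yes\\ \hline
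Cantor sets & No (Theorem \ref{thm_branching}) & No (Theorem \ref{thm_Cantor})\\ \hline
Arbitrary uncountable sets & No (Theorem \ref{thm_branching}) & Independent (Theorem \ref{thm_Svetic})\\ \hline
\end{tabular}
\end{center}
\medskip

The idea of the proof is as follows. Inside the pattern we find a binary tree whose splittings occur at very different scales. The positions of a real number $y$ modulo these scales behave like independent labels on the tree. We use them to define a critical percolation depending on a parameter $t$, in such a way that every copy of slope $t$ has a point $y$ that percolates. We then show that most $y$ do not percolate for any $t$ at all. This last fact is an analogue of the absence of exceptional times for critical dynamical percolation on regular trees, due to H\"aggstr\"om, Peres and Steif \cite{HPS}. We prove it directly for our model. There is no union bound over the slopes, and this is why the thinness of the pattern plays no role.

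We do not settle the conjecture of Erd\H{o}s for all infinite sets. By Theorem \ref{thm_sharp}(1), no argument that applies equally to smooth copies can do so. The sets constructed there are natural test cases.

\begin{question}
Is any of the sets constructed in the proof of Theorem \ref{thm_sharp}(1) measure universal?
\end{question}

Section \ref{sec:prelim} contains the preliminaries. Theorem \ref{thm_branching} is proved in Section \ref{sec:measure}, Theorem \ref{thm_Cantor} and its corollary in Section \ref{sec:generic}, Theorem \ref{thm_Svetic} in Section \ref{sec:Svetic}, and Theorem \ref{thm_sharp} in Section \ref{sec:sharp}.

\section{Preliminaries on percolation and trees}\label{sec:prelim}

Let $\Sigma_n$ be the set of binary words of length less than $n$, and write $\sigma\preceq\tau$ if $\sigma$ is a prefix of $\tau$. Let $\T=\R/2\Z$, and give $\T^{\Sigma_n}$ its Haar probability measure. Its elements $\theta=(\theta_\sigma)$ are called {\bf labelings}.

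\begin{definition}
Let $\theta$ be a labeling and $t\in(0,1]$. The edge from $\sigma$ to $\sigma0$ is {\bf $t$-open} if $\theta_\sigma\in[0,1]\pmod 2$. The edge from $\sigma$ to $\sigma1$ is {\bf $t$-open} if $\theta_\sigma\in[t-1,t]\pmod2$.

For a closed interval $I\subset(0,1]$, let $S_n(I)$ be the set of labelings for which there are $t\in I$ and $w\in\{0,1\}^n$ such that all edges on the path from the empty word to $w$ are $t$-open.
\end{definition}

The set $S_n(I)$ is compact, since it is the projection of a closed subset of $I\times\T^{\Sigma_n}$. Let $p_n(I)$ be its measure, with $p_n(\emptyset)=0$.

\begin{proposition}\label{prop_perc}
For every $u\in(0,1)$ we have $p_n([u,1])\to0$ as $n\to\infty$.
\end{proposition}

\begin{proof}
Let $I=[a,b]\subset[u,1]$. The numbers $p_n(I)$ decrease to a limit $p(I)$, which is monotone in $I$. For $s\in(0,1)$ put $I_s^+=I\cap[s,1]$ and $I_s^-=I\cap[0,s]$.

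We condition on the label of the root. If it equals $s$, the edge to $0$ is always open, and the edge to $1$ is $t$-open exactly when $t\ge s$. If it equals $s-1$, the edge to $0$ is never open, and the edge to $1$ is $t$-open exactly when $t\le s$. The two subtrees have independent labels, so
$$
p_{n+1}(I)=\frac12\int_0^1\big(p_n(I)+p_n(I_s^+)-p_n(I)p_n(I_s^+)\big)\,ds+\frac12\int_0^1p_n(I_s^-)\,ds.
$$
Letting $n\to\infty$ by dominated convergence and rearranging, we get
$$
p(I)\int_0^1p(I_s^+)\,ds=\int_0^1\big(p(I_s^-)+p(I_s^+)-p(I)\big)\,ds.
$$
On the left, $I_s^+=I$ for $s<u$. On the right, the integrand vanishes for $s\notin I$. Hence
\begin{equation}\label{eq_key}
u\,p(I)^2\le\int_a^b\big(p([a,s])+p([s,b])-p(I)\big)\,ds.
\end{equation}

By monotonicity the integrand is at most $p(I)$. Thus $p(I)\le|I|/u$, where $|I|=b-a$. It follows that
$$
c=\sup\{p(I)/|I| : I\subset[u,1]\text{ a non-degenerate closed interval}\}
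$$
is finite. The integrand in \eqref{eq_key} is then also at most $c|I|-p(I)$. Dividing by $|I|^2$ gives
$$
u\left(\frac{p(I)}{|I|}\right)^2+\frac{p(I)}{|I|}\le c.
$$
Taking the supremum over $I$ yields $uc^2+c\le c$. Therefore $c=0$.
\end{proof}

We next find suitable trees inside a pattern.

\begin{lemma}\label{lem_rank}
If $A^{(n)}\neq\emptyset$ for all $n$, then $A$ is branching. This applies to every uncountable set.
\end{lemma}

\begin{proof}
We show that each neighborhood of a point of $A^{(n)}$ contains an $n$-cluster lying in $A$. This is clear for $n=0$. An open neighborhood of a point of $A^{(n+1)}$ contains two points of $A^{(n)}$. Two $n$-clusters chosen sufficiently close to these points form an $(n+1)$-cluster. If $A$ is uncountable, its condensation points form a non-empty perfect subset of $\overline A$, and this subset lies in every $A^{(n)}$.
\end{proof}

\begin{lemma}\label{lem_tree}
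Let $A\subset\R^d$ be bounded and branching, let $n\ge1$ and $\gamma\in(0,1)$. There are points $a_w\in A$ for $w\in\{0,1\}^n$, numbers $0<r_\sigma\le\gamma$ for $\sigma\in\Sigma_n$, and a unit vector $e$, such that
\begin{enumerate}
\item[(a)] $\min(r_\sigma,r_\tau)\le\gamma\max(r_\sigma,r_\tau)$ whenever $\sigma\ne\tau$;
\item[(b)] $|a_{w'}-a_w-r_\sigma e|\le\gamma r_\sigma$ whenever $\sigma0\preceq w$ and $\sigma1\preceq w'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=\gamma/3$ and let $e_1,\dots,e_q$ be a $\beta$-net in the unit sphere. Put $M=n2^{n+1}$ and $N=qM$.

\smallskip
\emph{Step 1: separating the generations.} A cluster in $A$ splits repeatedly into subclusters $P_\sigma=P_{\sigma0}\cup P_{\sigma1}$, with
$$
\diam P_{\sigma i}\le\tfrac12\dist(P_{\sigma0},P_{\sigma1})\le\tfrac12\diam P_\sigma .
$$
Choose $h$ with $2^{-h}\max(1,\diam A)\le\beta$. In a sufficiently deep cluster, put $Q_{i_1\dots i_j}=P_{0^hi_10^h\cdots i_j0^h}$ for $0\le j\le N$. These sets are nested, $\diam Q_\emptyset\le\beta$, and $\diam Q_{\sigma i}\le\beta\dist(Q_{\sigma0},Q_{\sigma1})$. For $\sigma\in\Sigma_N$ choose $v_\sigma\in Q_{\sigma1}-Q_{\sigma0}$. Then $0<|v_\sigma|\le\beta$, and
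\begin{align}
|v-v_\sigma|&\le2\beta|v_\sigma| &&\text{for all }v\in Q_{\sigma1}-Q_{\sigma0},\label{eq_v1}\\
|v_\tau|&\le\beta|v_\sigma| &&\text{if }\sigma\preceq\tau,\ \sigma\ne\tau.\label{eq_v2}
\end{align}

\emph{Step 2: aligning the directions.} Give each $\sigma\in\Sigma_N$ a color $c$ such that $e_c$ is within $\beta$ of $v_\sigma/|v_\sigma|$. Call $\iota:\Sigma_j\to\Sigma_N$ an embedding if $\sigma i\preceq\tau$ implies $\iota(\sigma)i\preceq\iota(\tau)$. Let $H_c$ be the largest $j$ for which $\Sigma_j$ has an embedding with all values of color $c$.

It is a standard fact that $\sum_cH_c\ge N$, and we recall the induction. Suppose the root has color $c_0$. Of the two subtrees below the root, take one with the smaller value of $H_{c_0}$. On passing from this subtree to the whole tree, $H_{c_0}$ increases by at least one and no $H_c$ decreases. This proves the fact. So there is an embedding $\iota_1:\Sigma_M\to\Sigma_N$ with all values of one color $c$. Put $e=e_c$.

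\smallskip
\emph{Step 3: separating all the scales.} We choose an embedding $\iota_2:\Sigma_n\to\Sigma_M$ one word at a time, in order of length, and put $\iota=\iota_1\circ\iota_2$ and $r_\sigma=|v_{\iota(\sigma)}|$. Start with $\iota_2(\emptyset)=\emptyset$. The candidates for $\iota_2(\sigma i)$ are the words $\iota_2(\sigma)i0^j$, $0\le j<2^{n+1}$, which lie in $\Sigma_M$. By \eqref{eq_v2}, for each scale $r$ already chosen, at most two candidates give a scale in $(\gamma r,r/\gamma)$. Fewer than $2^n$ scales have been chosen, so some candidate preserves (a).

Finally, for $w=\sigma i$ of length $n$, choose $a_w\in Q_{\iota(\sigma)i}$. Then (b) follows from \eqref{eq_v1} and the choice of $e$.
\end{proof}

\section{Measure non-universality of branching sets}\label{sec:measure}

All our non-universality results follow from the next proposition. The modulus $\omega$ is fixed.

\begin{proposition}\label{prop_finite}
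Let $A\subset\R^d$ be bounded and branching, let $L\ge1$ and $\eps>0$. There are a finite set $F\subset A$ and a finite union $U\subset\R$ of open intervals with rational endpoints, with $m(U)<\eps$, having the following property. For every $f\in\F_L(A)$ there are $a\in F$ and an index $i$ with $f_i(a)\in U$.
\end{proposition}

\begin{proof}
Put $u=1/(2L^2)$ and $\eps'=\eps/(8L)$. By Proposition \ref{prop_perc}, choose $n\ge1$ so that $S=S_n([u,1])$ has measure less than $\eps'$. Since $S$ is compact, there is $\eta\in(0,u)$ such that its closed $\eta$-neighborhood $S^\eta$, in the maximum metric, also has measure less than $\eps'$. By Urysohn's lemma and the Stone--Weierstrass theorem, there is a trigonometric polynomial
$$
\varphi(\theta)=\sum_{\xi\in\Z^{\Sigma_n}}c_\xi\exp(\pi i\,\xi\cdot\theta)
$$
with $\varphi\ge0$ everywhere, $\varphi\ge1$ on $S^\eta$, and $c_0<\eps'$.

Apply Lemma \ref{lem_tree} with this $n$ and a small $\gamma$. Let $F=\{a_w\}$, and define
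$$
\Theta(y)=(y/r_\sigma\bmod2)_{\sigma\in\Sigma_n},\qquad C=\{y\in[-1,1]:\Theta(y)\in S^\eta\}.
$$
Let $\xi\ne0$ and $\gamma\|\xi\|_1\le1/2$. By (a), the term of $\sum_\sigma\xi_\sigma/r_\sigma$ with $\xi_\sigma\neq0$ and smallest $r_\sigma$ dominates, and $|\sum_\sigma\xi_\sigma/r_\sigma|\ge1/(2\gamma)$. As $\varphi$ has finitely many terms and does not depend on $\gamma$,
$$
m(C)\le\int_{-1}^1\varphi(\Theta(y))\,dy=2c_0+O(\gamma).
$$
We fix $\gamma$ so small that
$$
m(C)<4\eps',\qquad 2\gamma<1/L,\qquad 2\omega(2\gamma)+\gamma\le\eta/2.
$$
The compact set $LC\cup(-LC)$ has measure less than $\eps$. Cover it by a set $U$ of the required form with $m(U)<\eps$.

\medskip

Now let $f\in\F_L(A)$, and put $a=a_{00\dots0}$ and $b=a_{10\dots0}$. Choose an index $i$ and a sign so that $g=\pm f_i/L$ satisfies $g(b)-g(a)\ge|b-a|/L^2$. It suffices to find $w$ with $g(a_w)\in C$.

Put $t=\nabla g(a)\cdot e$. By (b), all $a_w$ lie in the closed ball of radius $2\gamma$ about $a$. On this ball $|g|\le1$, $|\nabla g|\le1$ and $|\nabla g-\nabla g(a)|\le\omega(2\gamma)$. So for $\sigma0\preceq w$ and $\sigma1\preceq w'$,
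\begin{equation}\label{eq_slope}
|g(a_{w'})-g(a_w)-tr_\sigma|\le\omega(2\gamma)|a_{w'}-a_w|+|a_{w'}-a_w-r_\sigma e|\le\frac\eta2\,r_\sigma .
\end{equation}
Applied to $a$ and $b$, this gives $t\ge(1-\gamma)/L^2-\eta/2\ge2u-\eta$. Hence $t\in[u,1]$.

For $\sigma\in\Sigma_n$ put $x_\sigma=g(a_{\sigma0\dots0})/r_\sigma$. Using \eqref{eq_slope} once in the first case and twice in the second, we have
\begin{equation}\label{eq_labels}
\left|\frac{g(a_w)}{r_\sigma}-(x_\sigma+t)\right|\le\eta\ \text{ if }\sigma1\preceq w,\qquad
\left|\frac{g(a_w)}{r_\sigma}-x_\sigma\right|\le\eta\ \text{ if }\sigma0\preceq w.
\end{equation}

We now walk down the tree from the root. Suppose we are at $\sigma$. If $x_\sigma\in[0,1]\pmod2$, we move to $\sigma0$ and set $\theta_\sigma=x_\sigma$. Otherwise $x_\sigma\in[-1,0]\pmod2$, and we move to $\sigma1$ and set $\theta_\sigma=x_\sigma+t$. In both cases the label $\theta_\sigma$ makes the edge we used $t$-open.

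The walk ends at some $w\in\{0,1\}^n$. For $\sigma$ off the path set $\theta_\sigma=g(a_w)/r_\sigma$. Then $\theta\in S$, and by \eqref{eq_labels} the labeling $\Theta(g(a_w))$ is within $\eta$ of $\theta$. Thus $g(a_w)\in C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_branching}]
For each $L\ge1$, Proposition \ref{prop_finite} gives a set $U_L$ with $m(U_L)<2^{-L}\eps$. Then $U=\bigcup_LU_L$ has the required property. For $\eps<1$, the compact set $([0,1]\setminus U)^d$ has positive measure and contains no affine copy of $A$. Unbounded sets are clearly not measure universal, so the remaining assertions follow from Lemma \ref{lem_rank}.
\end{proof}

\section{Generic non-universality of Cantor sets on $\R^d$}\label{sec:generic}

We pass from sets of small measure to an $F_\sigma$ null set by a nested construction of the kind used in \cite{Talagrand,EKM,SY}. To reduce to real-valued maps we use a theorem of Galvin \cite[Theorem 19.7]{Kechris}: if the two-element subsets of a Cantor set are partitioned into finitely many Borel classes, then some Cantor subset has all its two-element subsets in one class.

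\begin{proof}[Proof of Theorem \ref{thm_Cantor}]
We first treat copies lying in $\R$.

\medskip
{\bf Claim:} For every Cantor set $K\subset\R^d$ there is an $F_\sigma$ null set $M(K)\subset\R$ meeting every $\omega$-copy of $K$ in $\R$.
\medskip

We construct finite sets $F_j\subset K$ and radii $\rho_j>0$, starting with a one-point set $F_0$ and $\rho_0=1$. Let $j\ge1$. For each $a\in F_{j-1}$, the set $K\cap B(a,\rho_{j-1})$ is uncountable and hence branching. Apply Proposition \ref{prop_finite} to it with $L=j$ and $\eps=2^{-j}/\#F_{j-1}$. Let $F_j$ and $U_j$ be the unions of the resulting sets. Then $U_j$ is a finite union of intervals and $m(U_j)<2^{-j}$. Choose $\rho_j\le\rho_{j-1}/2$ so small that the closed $2j\rho_j$-neighborhood $C_j$ of $U_j$ still has measure less than $2^{-j}$. The set
$$
M(K)=\bigcup_{J\ge1}\bigcap_{j\ge J}C_j
$$
is $F_\sigma$ and null.

Let $f\in\F_L(K)$ be real-valued. Starting from any $a_{L-1}\in F_{L-1}$, we can choose successively, for $j\ge L$, points $a_j\in F_j$ with $|a_j-a_{j-1}|<\rho_{j-1}$ and $f(a_j)\in U_j$. They converge to some $a\in K$, and $|a-a_j|\le2\rho_j$. For all large $j$ we get $|f(a)-f(a_j)|\le2L\rho_j\le2j\rho_j$, so that $f(a)\in C_j$. Hence $f(a)\in M(K)$, which proves the claim.

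\medskip

By Galvin's theorem, for each $n\ge1$ there are a Cantor set $K_n\subset K$ of diameter less than $1/n$ and a unit vector $e_n$ such that $(b-a)/|b-a|$ is within $1/n$ of $e_n$ or $-e_n$ for all distinct $a,b\in K_n$. Put
$$
G=\R\setminus\bigcup_nM(K_n).
$$
This is a $G_\delta$ set of full measure, hence generic, and so is each $G^k$.

Let $f\in\F_L(K)$. Take $n>L$ with $L\omega(1/n)+L/n\le1/(4L)$, and fix $a_*\in K_n$. For all $i$ and all distinct $a,b\in K_n$,
$$
\left|\frac{|f_i(b)-f_i(a)|}{|b-a|}-|\nabla f_i(a_*)\cdot e_n|\right|\le\frac1{4L}.
$$
For some $i$, one of these difference quotients is at least $1/L$. For this $i$, all of them are then at least $1/(2L)$, so $f_i\in\F_{2L}(K_n)$. By the claim, $f_i(K_n)\not\subset G$. Therefore $f(K)\not\subset G^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_degenerate}]
(1) We use induction on $d$. There is nothing to prove if $K$ is countable, which includes the case $d=0$. Otherwise $K$ contains a Cantor set, so there is a generic $G_1\subset\R$ such that $G_1^d$ contains no affine copy of $K$. Let $W$ be the span of the gradients of all affine $g$ with $g(K)\subset G_1$. If $W=\R^d$, then $d$ such functions with independent gradients would give an affine copy of $K$ in $G_1^d$. So $\dim W<d$.

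Let $K'$ be the orthogonal projection of $K$ onto $W$, and let $G_2$ be the generic set given by the induction hypothesis for $K'$. If $g(K)\subset G_1\cap G_2$, then $g(K)=g(K')$, and this set is countable. So $G=G_1\cap G_2$ works.

(2) Apply Theorem \ref{thm_Cantor} with $\omega(r)=r$ to each of the countably many non-empty clopen subsets of $K$, and intersect the resulting generic sets. Since $f'$ has finitely many zeros in $K$, the set $f(K')$ is an $\omega$-copy of $K'$ for some such subset $K'$.
\end{proof}

\section{Full measure universality of uncountable sets}\label{sec:Svetic}

The failure of (S) under Martin's axiom is a standard observation. For the other half we follow Carlson's proof \cite{Carlson} of the corresponding statement for translates, with Proposition \ref{prop_finite} as the new ingredient. The facts on forcing and Martin's axiom that we use can be found in \cite{Kunen}.

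\begin{proof}[Proof of Theorem \ref{thm_Svetic}]
Under Martin's axiom with $2^{\aleph_0}>\aleph_1$, a union of $\aleph_1$ null sets is null. Let $X\subset[0,1/2]$ have cardinality $\aleph_1$, and let $Z$ be null. Then $Z-X$ is null, and each $t\in[0,1/2]\setminus(Z-X)$ gives $t+X\subset[0,1]\setminus Z$. So (S) fails.

Now let $\mathbb P$ be the set of finite partial functions from $\aleph_2\times\N$ to $\N$, and let $X$ be an uncountable set of reals in a $\mathbb P$-generic extension. We may assume that $X$ is bounded and has cardinality $\aleph_1$. Such a set lies in an intermediate model over which the extension is again $\mathbb P$-generic. So we may also assume that $X$ is in the ground model.

For each $n$, list as $U_{n,j}$, $j\in\N$, the finite unions of rational open intervals of measure less than $2^{-n}$. Let $h(n)$ be the value of the generic function at $(0,n)$. We show that the null set
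$$
Z=\bigcap_J\bigcup_{n\ge J}U_{n,h(n)}
$$
meets every affine copy of $X$ in the extension.

Suppose not. Then there are an integer $L$, names $\dot t,\dot\lambda$ and a condition $p$ forcing that $|\dot t|\le L$, $1/L\le|\dot\lambda|\le L$ and $(\dot t+\dot\lambda X)\cap\dot Z=\emptyset$. For each $x\in X$ choose an integer $n_x$ and an extension $p_x$ of $p$ forcing
\begin{equation}\label{eq_force}
\dot t+\dot\lambda x\notin U_{n,\dot h(n)}\quad\text{for all }n\ge n_x .
\end{equation}
By the $\Delta$-system lemma there is an uncountable $Y\subset X$ such that the conditions $p_x$, $x\in Y$, are pairwise compatible. Shrinking $Y$, we may assume that they have the same restriction to $\{0\}\times\N$, and that $n_x$ is constant on $Y$. Choose $n\ge n_x$ with $(0,n)$ outside their domains.

Proposition \ref{prop_finite}, applied to $Y$, gives a finite $F\subset Y$ and an index $j$ such that $t+\lambda F$ meets $U_{n,j}$ whenever $|t|\le L$ and $1/L\le|\lambda|\le L$. This remains true in the extension. Indeed, by compactness it is witnessed by finitely many closed rational boxes covering the parameter set, on each of which a fixed point of $F$ is sent into a fixed interval of $U_{n,j}$. Hence the condition
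$$
\{((0,n),j)\}\cup\bigcup_{x\in F}p_x
$$
forces $\dot t+\dot\lambda F$ to meet $U_{n,\dot h(n)}$, contradicting \eqref{eq_force}. Thus $[0,1]\setminus Z$ contains no affine copy of $X$.
\end{proof}

\section{Smooth universality of thin sets}\label{sec:sharp}

Both parts of Theorem \ref{thm_sharp} come from one construction. Fix an integer $c\ge10$ and put
$$
\ell_i=2^{-(2i+c)!}\quad(i\ge0),\qquad r_i=2^{-(2i+c-1)!},\quad \kappa_i=\frac{2r_i}{\ell_{i-1}}\quad(i\ge1).
$$
Then $\ell_0>r_1>\ell_1>r_2>\cdots$, $\ell_i=r_i^{2i+c}$ and $\kappa_i\le2^{-i-c}$. Suppose that each index $i\ge1$ is given a {\bf parent} $i^-\in\{0,\dots,i-1\}$. Define
$$
a_0=0,\qquad a_i=a_{i^-}+r_i,\qquad A=\overline{\{a_i:i\ge0\}}.
$$
We also fix {\bf tolerances} $\eps_i\in[0,1/64]$ with $\eps_i\to0$ and $\eps_ir_i\in\ell_i\Z$.

\begin{lemma}\label{lem_extend}
Suppose that the real numbers $b_i$ satisfy
\begin{equation}\label{eq_b}
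|b_i-b_{i^-}-r_i|\le\eps_ir_i+\ell_i
\end{equation}
for all $i\ge1$. Then there is a $C^1$ map $f:\R\to\R$ with $|f'-1|\le1/2$ and $f(a_i)=b_i$ for all $i$. If all $\eps_i=0$, then $f$ can be taken $C^\infty$.
\end{lemma}

\begin{proof}
Let $\psi$ be a smooth function supported in $[-1/4,1/4]$, equal to $1$ on $[-1/8,1/8]$, with $|\psi'|\le10$. Put $\psi_i(x)=\psi((x-a_i)/r_i)$ and
$$
f(x)=b_0+x+\sum_{i\ge1}(b_i-b_{i^-}-r_i)\psi_i(x).
$$
If $j$ equals $i$ or is a descendant of $i$, then $|a_j-a_i|\le2r_{i+1}$. Otherwise $|a_j-a_i|\ge r_i/2$. So $\psi_i(a_j)$ is $1$ in the first case and $0$ in the second, which gives $f(a_j)=b_j$.

The same estimates show that the support of $\psi_i'$ has distance at least $r_i/16$ from every $a_j$. It is therefore disjoint from the support of $\psi_j'$ for $j>i$. The derivative of the $i$-th term is bounded by $10(\eps_i+\ell_i/r_i)$, which is at most $1/2$ and tends to $0$. Hence the differentiated series converges uniformly, and $|f'-1|\le1/2$. If all $\eps_i=0$, the $k$-th derivative of the $i$-th term is $O_k(r_i^{2i+c-k})$, which is summable for every $k$.
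\end{proof}

Let $E$ be a compact subset of $J_0=[0,\ell_0)$. A {\bf cell of level $i$} is an interval $[k\ell_i,(k+1)\ell_i)\subset J_0$ with $k\in\Z$. Fix $N\ge1$. By downward induction on $i\le N$, we define when a cell of level $i$ {\bf accepts} an index $j\le i$. If it does not, it {\bf rejects} $j$.
\begin{itemize}
\item A cell of level $N$ accepts every $j\le N$ if it meets $E$, and accepts none otherwise.
\item A cell of level $i-1$ accepts $j\ne i^-$ if one of its subcells of level $i$ accepts $j$.
\item A cell of level $i-1$ accepts $i^-$ if it has subcells $J'$ and $J'+s$ of level $i$, with $r_i\le s\le(1+\eps_i)r_i$, which accept $i^-$ and $i$ respectively.
\end{itemize}

\begin{lemma}\label{lem_accept}
If $J_0$ accepts $0$ for arbitrarily large $N$, then $f(A)\subset E$ for a map $f$ as in Lemma \ref{lem_extend}.
\end{lemma}

\begin{proof}
Fix such an $N$. Following the definition from level $0$ to level $N$, we choose cells $J_j^i$ of level $i$ accepting $j$, for $j\le i\le N$, so that $J_j^i\subset J_j^{i-1}$ for $j<i$, and $J_i^i=J_{i^-}^i+s_i$ with $r_i\le s_i\le(1+\eps_i)r_i$. Any points $b_j\in E\cap J_j^N$ satisfy \eqref{eq_b} for $i\le N$. By compactness of $E$, there is an infinite sequence in $E$ satisfying \eqref{eq_b}. Lemma \ref{lem_extend} then gives $f$, and $f(A)\subset E$ since $E$ is closed.
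\end{proof}

To show that $J_0$ accepts $0$ we use a potential. Given weights $q_j\in[0,1]$, let $\Psi_i(y)$ be the product of the $q_j$ over those $j\le i$ rejected by the cell of level $i$ containing $y$. The empty product is $1$.

\begin{lemma}\label{lem_potential}
Let $1\le i\le N$, and suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $q_{i^-}=h/(h+1)$ and $q_i=(h-1)/h$ for some $h\ge1$;
\item[(b)] $q_{i^-}=q_i=1/(1+\eps_i)$.
\end{enumerate}
Then on each cell $J$ of level $i-1$, the average of $\Psi_i$ is at most $\Psi_{i-1}+\kappa_i$.
\end{lemma}

\begin{proof}
An index $j\ne i^-$ rejected by $J$ is rejected by all its subcells of level $i$. So if $J$ accepts $i^-$, then $\Psi_i\le\Psi_{i-1}$ on $J$.

Suppose that $J$ rejects $i^-$. Write $q=q_{i^-}$, $q'=q_i$, $r=r_i$ and $\eps=\eps_i$. Let $X$ and $Y$ be the unions of the subcells of $J$ of level $i$ accepting $i^-$ and $i$, respectively. After factoring out the other indices rejected by $J$, it is enough to show that
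\begin{equation}\label{eq_product}
\big(q+(1-q)1_X\big)\big(q'+(1-q')1_Y\big)
\end{equation}
has average at most $q+\kappa_i$ on $J$. Let $x,y,z$ be the proportions of $J$ occupied by $X$, $Y$ and $X\cap Y$.

Since $J$ rejects $i^-$, the set $W=X+[r,r+\eps r]$ is disjoint from $Y$. Let $[\alpha+r,\beta)$ be a component of $W$, and let $X'$ be the set of $\xi\in X$ with $\xi+r$ in this component. Then $X'\subset[\alpha,\beta-r-\eps r)$, so the component has length at least $m(X')+\eps r$. Also $X'\cap Y\subset X'\setminus W\subset[\alpha,\alpha+r)$, so $m(X'\cap Y)\le r$. Summing over the components gives $m(W)\ge m(X)+\eps\,m(X\cap Y)$. As $W$ and $Y$ are disjoint subsets of $J+[0,2r]$, we obtain
$$
x+y+\eps z\le1+\kappa_i .
$$
In case (a), using $z\le x$, the average of \eqref{eq_product} is
$$
\frac{h-1}{h+1}+\frac{(h-1)x+hy+z}{h(h+1)}\le\frac{h-1+x+y}{h+1}\le q+\kappa_i .
$$
In case (b) we have $1-q=\eps q$, and the average is $q^2\big(1+\eps(x+y+\eps z)\big)\le q+\kappa_i$.
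\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sharp}]
By the Lebesgue density theorem, inner regularity and an affine change of variable, it suffices to treat compact sets $E\subset J_0$ with $m(E)/\ell_0$ as close to $1$ as we wish.

\medskip
(1) Let $g(j)$ be the generation of $j$, so that $g(0)=0$ and $g(j)=g(j^-)+1$. Choose the parents so that $g(j)\le n$ for all $j$, and every $j$ with $g(j)<n$ has infinitely many children. Then $a_j\in A^{(n-g(j))}$, so $0\in A^{(n)}$. Take $c$ with $2^{-c}<1/(n+1)$, take all $\eps_i=0$, and put
$$
q_j=\frac{n-g(j)}{n-g(j)+1}.
$$
Case (a) of Lemma \ref{lem_potential} applies at every level, and $\Psi_N=1$ on $E$. If $J_0$ rejects $0$ for some $N$, then $\Psi_0=n/(n+1)$, and therefore
$$
\frac{m(E)}{\ell_0}\le\frac1{\ell_0}\int_{J_0}\Psi_N\le\frac n{n+1}+2^{-c}.
$$
The right side is a constant less than $1$, so this fails when $m(E)/\ell_0$ is close enough to $1$. Lemma \ref{lem_accept} now gives the required $C^\infty$ diffeomorphism.

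\medskip
(2) Choose the parents so that every index has infinitely many children. Then $A$ is perfect. For each $i$ it is covered by $i+1$ intervals of length $2r_{i+1}$, so it is null and hence a Cantor set.

The tolerances will depend on $E$. Put $\tau_j=2^{-j-6}$ and $\pi_j=\prod_{k=0}^j(\tau_k/4)$. Choose levels $0=n_0<n_1<\cdots$ so that the union $C_j$ of the cells of level $n_j$ meeting $E$ satisfies
$$
m(C_j\setminus E)\le2^{-j-2}\pi_j\ell_0 .
$$
For $j=0$ this is our density assumption, and for $j\ge1$ it is possible because $E$ is compact. Set $\eps_i=\tau_j$ for $n_j<i\le n_{j+1}$. Since $j<i$ here, $\eps_ir_i\in\ell_i\Z$.

Fix $k\ge1$ and take $N=n_k$. For $j\le k$, let $B_j\subset C_j$ be the union of the cells of level $n_j$ that meet $E$ and reject some index. Then $B_k=\emptyset$.

For $j<k$, apply case (b) of Lemma \ref{lem_potential} to the levels $n_j<i\le n_{j+1}$, with all weights equal to $1/(1+\tau_j)$. On each cell of $B_j$, the average of $\Psi_{n_{j+1}}$ is at most
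$$
\frac1{1+\tau_j}+\sum_{i>j}\kappa_i\le1-\frac{\tau_j}4 .
$$
On the other hand $\Psi_{n_{j+1}}=1$ on $C_{j+1}\setminus B_{j+1}$, which contains $E\setminus B_{j+1}$. So a proportion at least $\tau_j/4$ of each cell of $B_j$ lies in $B_{j+1}\cup(C_j\setminus E)$. Thus
$$
\frac{\tau_j}4\,m(B_j)\le m(B_{j+1})+m(C_j\setminus E).
$$
Iterating, we find $m(B_0)\le\sum_{j<k}m(C_j\setminus E)/\pi_j\le\ell_0/2$. Since $B_0$ is either empty or all of $J_0$, it is empty, and $J_0$ accepts $0$. This holds for every $k$, so Lemma \ref{lem_accept} completes the proof.
\end{proof}

\end{document}
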